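\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\toba}[1]{{\mathfrak B}(#1)}
\newcommand{\oB}{\overline{\mathfrak B}}
\newcommand{\oG}{\overline G}
\newcommand{\oX}{\overline X}
\newcommand{\oT}{\overline T}
\newcommand{\oV}{\overline V}
\newcommand{\ox}{\bar x}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\Sy}{{\mathbb S}}
\newcommand{\Al}{{\mathbb A}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\orb}{\mathcal O}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
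\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\St}{\operatorname{St}}

\begin{document}

\title{On Nichols algebras of finite dimension over finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 16T05; Secondary 20D06}
\begin{abstract}
We prove that, in characteristic $0$, the known list of finite
dimensional Nichols algebras over finite groups is complete up to
finitely many exceptions, and that there is no exception of dimension
$<2^{23}$. It follows that, for all but finitely many non-abelian
finite simple groups, the group algebra is the only finite dimensional
pointed Hopf algebra with that group of group-likes.
\end{abstract}
\maketitle

\section{Introduction, notation, preliminaries}

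\subsection{Introduction}
To classify finite dimensional pointed Hopf algebras one must first know
which Yetter--Drinfeld modules $V$ over a finite group have a finite
dimensional Nichols algebra $\toba V$. Gra\~na \cite{G} answered this for
$\dim\toba V<32$ and for $\dim\toba V=p^3$. Large parts of the general
problem have since been solved. The diagonal case is due to Heckenberger
\cite{H}, the non-simple modules over non-abelian groups to Heckenberger
and Vendramin \cite{HV1,HV2}, and the simple modules over solvable groups
to Andruskiewitsch, Heckenberger and Vendramin \cite{AHV}, following
\cite{HMV}.

What remains is the case of a simple module whose support generates a
non-solvable group. Two examples are known here, both supported on the
transpositions of $\Sy_5$. Many conjugacy classes have been discarded by
looking at their subracks (see \cite{AFGV,AC} and the references there),
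and the transpositions of $\Sy_6$ were recently discarded in \cite{FK}.
However, infinitely many classes have only abelian proper subracks; the
$p$-cycles in suitable $\Al_p$ and many irreducible classes in
$\PSL_n(Q)$ are of this kind. Even the conjecture that a non-abelian
simple group carries no finite dimensional Nichols algebra other than the
base field was open for infinitely many groups, namely $\PSL_2(Q)$ with
$Q\equiv3\bmod4$ and the Steinberg groups \cite[\S1.1]{AC}.

In this article we treat all finite groups, and all cocycles, at once.
Two of our tools are borrowed. The first is the idea of \cite{HMV,AHV}
that a new primitive element appearing modulo a prime contradicts
\cite{HV1}. The second is the semisimplification functor of \cite{FK},
where primitive elements of the two kinds we use in \ref{norm} and
\ref{star} were found for $\Sy_6$. A third tool is a divisibility
condition on Hurwitz orbits of triples (see \ref{cubic}). These orbits
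were brought into the subject in \cite{HLV}, and the use of an Euler
number to constrain their size is in the spirit of \cite{Ch}. We also use
the classification of finite simple groups. Specifically, we have:

\begin{thm}\label{main}
There is a finite set $\mathcal E$ of braided vector spaces, all of
Nichols rank $\ge2^{23}$, with the following property. Let $V$ be a
Yetter--Drinfeld module over any finite group, with $\dim\toba V<\infty$.
Then $V=V_1\oplus\cdots\oplus V_n$, where $c^2=\id$ on $V_i\otimes V_j$
for $i\ne j$ (so that $\dim\toba V=\prod_i\dim\toba{V_i}$), and each
$V_i$ is
\begin{itemize}
\item of diagonal type, hence described in \cite{H}, or
\item a braid-indecomposable sum of at least two simple modules over a
non-abelian group, hence listed in \cite{HV1,HV2}, or
\item one of the modules in the table of \ref{small}, or
\item a member of $\mathcal E$.
\end{itemize}
In particular, the first three items classify all Nichols algebras of
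dimension $<2^{23}$ over finite groups.
\end{thm}

We expect that $\mathcal E$ can be taken empty, which would be the full
classification. We do not prove this, and we give no explicit bound for
the members of $\mathcal E$. Consequences for simple groups and for
Nichols algebras of dimension $p^n$ are given in \ref{cors}.

\subsection{Notation}
The base field is algebraically closed of characteristic $0$, except when
we reduce modulo a prime. The \emph{Nichols rank} of $V$ is
$\dim\toba V$. For a diagonal braiding with matrix $(q_{ij})$ we put
$\tilde q_{ij}=q_{ij}q_{ji}$.

For a group $G$ we write $G'$, $Z(G)$ and $Z_\infty(G)$ for the derived
subgroup, the center and the hypercenter. The orbit of $x$ under
conjugation by $H$ is $x^H$, and $[A,x,x]=[[A,x],x]$. A \emph{subrack} of
the support $X$ of $V$ is a subset $Y$ stable under conjugation by its
own elements. Then $V_Y=\oplus_{y\in Y}V_y$ is a Yetter--Drinfeld module
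over $\langle Y\rangle$, and $\toba{V_Y}\subseteq\toba V$.

The braid group $\BB_n$ acts on $V^{\otimes n}$ through $c$, and on $X^n$
through $\sigma:(y,y')\mapsto(yy'y^{-1},y)$. Its orbits on $X^n$ are the
\emph{Hurwitz orbits}. The product of the entries is constant on an
orbit, and the full twist $\theta$ acts as conjugation by this product.
The quantum symmetrizer preserves the span of each Hurwitz orbit, so that
$\toba V$ is graded by Hurwitz orbits.

\begin{defn}
We call $V$ \emph{elementary} if it has finite Nichols rank and is a
simple Yetter--Drinfeld module over a finite non-abelian group
$G\subseteq\GL(V)$ generated by its support $X$. We then fix $x\in X$,
let $q$ be the scalar by which $x$ acts on $V_x$, and let $N$ be the
order of $q$. A bar denotes the image in $\oG=G/Z_\infty(G)$.
\end{defn}

\subsection{Preliminaries}
We state the results on Nichols algebras that we shall use. Parts (2),
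(3), (4) and (6) concern characteristic $0$.

\begin{thm}\label{known}
\begin{enumerate}
\item \cite[Thm.~2.1]{HV1} Let $U,W$ be absolutely simple modules, over
any field, whose supports generate a non-solvable group. If $U\oplus W$
has finite Nichols rank, then $c^2=\id$ on $U\otimes W$.
\item \cite{HV1,HV2} Let $V$ have finite Nichols rank and let $Y$ be a
subrack of its support. If two $\langle Y\rangle$-orbits in $Y$ do not
commute elementwise, then one has $2$ elements and the other at most $4$.
\item \cite[Thm.~1.2]{AHV} Let $V$ have finite Nichols rank, and let its
support be a conjugacy class generating $G$. If the solvable radical of
$G$ is not $Z_\infty(G)$, then $V$ is in one of the first five rows of
the table in \ref{small}. In particular $G$ is solvable, $\dim V\le7$ and
$N\le3$.
\item \cite[Thm.~1.1]{FK} If the support of $V$ is the rack of
transpositions of $\Sy_6$, then $V$ has infinite Nichols rank.
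\item \cite{HS,CH} Let $U$ be of diagonal type and finite Nichols rank,
over any field. If all $q_{ij}$ equal a root of unity of order $\ge3$,
then $\dim U\le2$. In any case, for each $i$ there are at most $7$
indices $j\neq i$ with $\tilde q_{ij}\ne1$.
\item \cite{H} Let $U$ be of diagonal type and finite Nichols rank, with
$\dim U=2$, $q_{11}=q_{22}=q$ and $\tilde q=\tilde q_{12}\ne1$. Then
$\tilde q=q^{-1}$, or $q=-1$, or $\tilde q$ has order $12$ and
$q=-\tilde q^2$.
\end{enumerate}
\end{thm}

The last claim of (5) holds because the irreducible finite Weyl groupoids
of rank $>8$ have Dynkin diagrams of types $A,B,C,D,D'$.

\begin{thm}\label{semi}\cite[\S2]{FK}
Let $\FF$ be a field of characteristic $\ell$, and let $g\in G$ be such
that $g^\ell$ is central. There is an additive braided monoidal functor
$S_g$ from the Yetter--Drinfeld modules over $\FF G$ on which $g^\ell$
acts trivially to ${}^{C_G(g)}_{C_G(g)}\mathcal{YD}\boxtimes
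\operatorname{Ver}_\ell$. It kills the Jordan blocks of $g$ of size
$\ell$. It takes a block of size $1$ to an even line and, for odd $\ell$,
a block of size $\ell-1$ to an odd line.
\end{thm}

Thus $S_g$ takes a finite dimensional braided Hopf algebra to a Hopf
algebra of finite length. Any braided vector space spanned by primitive
even or odd lines in the latter has finite Nichols rank. The parities do
not affect the numbers $\tilde q_{ij}$.

\section{On the group generated by the support}\label{group}

In this section $V$ is elementary.

\begin{lem}\label{local}
Let $x\in H\le G$, $K=\langle x^H\rangle$, $Y=x^K$ and
$J=\langle Y\rangle$. Either $|Y|\le2$, or $Y$ is a single $J$-orbit
which commutes with the other $K$-orbits in $x^H$. Moreover:
\begin{enumerate}
\item if $K$ is solvable then $|Y|\le7$;
\item if $K$ is not solvable then $J$ is not solvable, its solvable
radical is $Z_\infty(J)$, and $H$ has a component.
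\end{enumerate}
\end{lem}
\begin{proof}
The $K$-orbits in $x^H$ are conjugate under $H$. If $Y$ fails to commute
with another one, then all have size $2$ by \ref{known}(2), and $K/Z(K)$
is a $2$-group. Otherwise $K$ is a central product of conjugates of $J$,
and we apply \ref{known}(3) to $V_Y$. Note that a nilpotent group
generated by one conjugacy class is cyclic. In case (2), a simple factor
of the socle of $J/Z_\infty(J)$ lifts to a quasisimple subnormal subgroup
of $H$.
\end{proof}

Let $A$ be an $\ox$-invariant abelian section of a solvable subgroup of
$\oG$ normalized by $\ox$. Suppose that $A$ has $d$ generators and that
$\ox^e$ acts trivially on it. Then
\begin{equation}\label{seven}
|A:C_A(\ox)|\,e^{-d}\le|[A,\ox,\ox]|\le7.
\end{equation}
Indeed, $C_A(\ox)\cap[A,\ox]$ has exponent dividing $e$, and the orbit of
$\ox$ under $[A,\ox]$ has $|[A,\ox,\ox]|$ elements.

\begin{lem}\label{over}
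A non-central element $g$ of a finite group $\Gamma$ is non-central in
some solvable subgroup.
\end{lem}
\begin{proof}
Let $\Gamma$ be a minimal counterexample, so that $g$ is central in every
proper subgroup containing it. If the solvable radical $R$ were
non-trivial, $g$ would be central modulo $R$. Then
$\langle g,\gamma,R\rangle$ would be solvable for every $\gamma$, which
is absurd. So $R=1$, and $\Gamma=M\langle g\rangle$ with $M$ the unique
minimal normal subgroup.

Let $h\in\langle g\rangle$ have prime order $\ell$. The normalizer of
each non-trivial $\ell$-subgroup of $C_\Gamma(g)$ is proper and contains
$g$, so it lies in $C_\Gamma(g)$. Hence $C_\Gamma(g)$ contains a Sylow
$\ell$-subgroup of $\Gamma$ and controls its fusion, so $h$ is isolated.
By the $Z_\ell^*$-theorem \cite{GR}, $\ell\nmid|M|$. Therefore $g$ acts
coprimely on $M$. For each prime it normalizes, and so centralizes, a
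Sylow subgroup of $M$. This is a contradiction.
\end{proof}

\begin{prop}\label{almost}
If $G$ is not solvable then $\oG$ is almost simple.
\end{prop}
\begin{proof}
By \ref{known}(3), $\oG$ has trivial solvable radical. Suppose that $\ox$
permutes cyclically $t\ge2$ simple factors $L$ of the socle, say by
$(u_1,\dots,u_t)\mapsto(g(u_t),u_1,\dots,u_{t-1})$. For a solvable
$g$-invariant $U\le L$ we apply \ref{local} to the preimage of
$U^t\langle\ox\rangle$. Here $\overline K=D\langle\ox\rangle$, where
$D=[U^t,\ox]$ is the kernel of the product map $U^t\to U/U'[U,g]$.

If $g=1$, take $U$ of prime order $\ell\ge5$. For $t\ge3$ we get
$|\overline Y|\ge25$. For $t=2$ we get $\overline Y=\Aff(\ell,-1)$. Both
are excluded by \ref{known}(3).

If $g\ne1$, then by \ref{over} we can choose $U$ with
$n=|U:C_U(g)|\ge2$. Since $|[U,g]|\ge n$ and $C_D(\ox)$ embeds in
$C_U(g)$, we have $|\overline Y|\ge|U|^{t-2}n^2$. This exceeds $7$ unless
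$t=n=2$. In that case $|\overline Y|\ge4$ and
$\overline Y\subseteq(C_U(g)\times C_U(g))\ox$, so $\ox^2$ is central in
$\overline J$. But $D$ does not centralize $\ox^2$. Hence $\overline Y$
is not a single $\overline J$-orbit, contrary to \ref{local}.

Thus $\ox$ normalizes every simple factor. As $\oX$ generates $\oG$, the
factors are normal and $\ox$ centralizes none of them. Suppose that there
are two factors $L_1,L_2$. Choose a solvable $\ox$-invariant $U\le L_1$
with $[U,\ox]\ne1$, and let $H$ be the preimage of
$UL_2\langle\ox\rangle$. Then $K$ is not solvable. No two $K$-orbits in
$x^H$ commute, since they induce the same automorphisms of $L_2$. So
$x^H=Y$ and $K=J$. By \ref{local}(2), $\overline K/L_2$ is nilpotent. It
is generated by one class, hence cyclic, and this forces $[U,\ox]=1$.
\end{proof}

We call the socle $L$ of $\oG$ the \emph{socle of $V$}.

\begin{rem}\label{pass}
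Let $E\le\oG$ be a central product of quasisimple groups which are
permuted transitively, and not centralized, by $\ox$. Let $\widetilde E$
be the perfect core of its preimage. Then $Y=x^{\widetilde E}$ is a
conjugacy class generating $\widetilde E\langle x\rangle$, and $V_Y$ is
simple by \ref{known}(1). So $V_Y$ is elementary, and $E$ is quasisimple
by \ref{almost}. When we replace $V$ by $V_Y$ we say that we \emph{pass
to} $E$. Passing to $L$, we may assume that $G=G'\langle x\rangle$ with
$G'$ quasisimple.
\end{rem}

\begin{lem}\label{finite}
Only finitely many braided vector spaces are elementary with a given
socle $L$.
\end{lem}
\begin{proof}
The index of $Z_\infty(G)$ is bounded, hence so is the order of the
nilpotent residual of $G$ \cite{KOS}. The quotient by this residual is
cyclic, so $|X|$ is bounded. Fix the rack $X$. Its enveloping group $G_X$
has finite derived subgroup, and the centralizer of $x$ in $G_X$ is
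$C_0\times\langle x\rangle$ with $C_0\le G_X'$. So $V$ is determined by
$q$ and an irreducible representation of $C_0$, and it suffices to bound
$N$.

By \ref{over}, $x$ is non-central in a solvable subgroup $H$. By
\ref{local}, either \ref{known}(3) applies to a subrack and $N\le3$, or
$x^H$ contains two commuting elements. In the second case common
eigenvectors span a diagonal subspace with $\tilde q=q^2\zeta$, where
$\zeta^{|G'_X|}=1$. Then \ref{known}(6) bounds $N$.
\end{proof}

\section{On reduction modulo a prime}\label{reduction}

In this section $V$ is elementary, $\dim V_x=1$, $G'$ is quasisimple, and
$C_G(G')$ is the group $Z$ of scalars in $G$. Thus $\oG=G/Z$, and $G'$ is
transitive on $X$.

In a suitable basis $G$ acts by monomial matrices whose non-zero entries
are roots of unity. Given a prime $\ell$, let $R$ be a discrete valuation
ring of residue characteristic $\ell$ containing these entries, and let
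$V_R$ be the span of the basis. Let $\oV$ and $\oB$ be the reductions to
$\FF=\overline\FF_\ell$ of $V_R$ and of the $R$-algebra it generates in
$\toba V$. Then $\oB$ is a braided Hopf algebra of dimension
$\dim\toba V$, graded by Hurwitz orbits, and it maps onto $\toba\oV$.

\begin{lem}\label{rigid}
The map $\oB\to\toba\oV$ is injective
\begin{enumerate}
\item on the reduction of $\toba{V_Y}$, for each proper subrack $Y$;
\item in degree $2$;
\item on the component of each Hurwitz orbit in $X^3$ with non-central
product.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P$ be the space of primitive elements of $\oB$ of some degree
$\ge2$, and let $W$ be a composition factor of $P$. Then $\oV\oplus P$
has finite Nichols rank. So has its subquotient $\oV\oplus W$, and
$c^2=\id$ on $\oV\otimes W$ by \ref{known}(1). This means that $W$ has
central degree and that all elements of $X$ act on it by the same scalar.
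So $G'$ acts trivially on $W$ and, being perfect, on $P$. Therefore $P$
lives on Hurwitz orbits which are stable under $G'$.

An element of least degree in the kernel is primitive. An orbit contained
in a proper subrack is not $G'$-stable, and neither is an orbit with
non-central product. Nor is an orbit in $X^2$, since then $G$ would be
generated by two elements with central product. This gives (1) and (2),
and then (3).
\end{proof}

Let $(y_1,y_2)\in X^2$ have a Hurwitz orbit of size $m$. Then $(-c)^m$
acts on $V_{y_1}\otimes V_{y_2}$ by a scalar $\lambda$. The kernel of
$1+c$ on the span of the orbit is a line if $\lambda=1$, and zero
otherwise.

\begin{lem}\label{deg2}
\begin{enumerate}
\item $N$ is a prime.
\item If $y_1\neq y_2$ commute, then $\lambda=\tilde q_{12}=1$.
\item If $\lambda$ has prime power order, then $\lambda=1$.
\end{enumerate}
\end{lem}
\begin{proof}
If $N$ is composite, the Nichols rank of $V_x$ drops modulo a prime
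divisor of $N$. This contradicts \ref{rigid}(1).

For (2), suppose that $\tilde q\neq1$ and use \ref{known}(6). If
$\tilde q=q^{-1}$, the Nichols rank drops from $N^3$ to $N^2$ modulo $N$.
If $q=-1$, the rank is $4\ord\tilde q$, and it drops modulo a prime
divisor of $\ord\tilde q$. In the last case $\tilde q\equiv q^{-1}$
modulo $2$, so a quantum Serre relation of degree $3$ holds modulo $2$
but not in characteristic $0$. Each case contradicts \ref{rigid}(1).

Finally, (3) follows from \ref{rigid}(2).
\end{proof}

We shall need a formula for $\lambda$. Let $a=y_1y_2$. Then $c^2$ acts on
$V_{y_1}\otimes V_{y_2}$ as $q^{-2}a\otimes a$. For odd $m$ we have
$c^m(v\otimes v')=q^{-m}\Delta v'\otimes\Delta v$, where
$\Delta=a^{(m-1)/2}y_1$ interchanges $y_1,y_2$ and $\Delta^2=a^m$. Hence
\begin{equation}\label{hol}
\lambda=a^m\in Z\qquad\text{if $q=-1$ and
$Z(\langle y_1,y_2\rangle)\subseteq Z$.}
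\end{equation}
In this case $m$ is either $\ord\bar a$ or $2\ord\bar a$.

We turn to degree $3$. Suppose that $\lambda=1$ for all pairs; in
particular $q=-1$. Let $\orb\subseteq X^3$ be a Hurwitz orbit, and let
$k$ be the order of $\theta$ on $\orb$. If the generators of $\BB_3$ act
by $-c$, then the span $M$ of $\orb$ is induced from a character $\psi$
of the stabilizer of a triple.

Now $\BB_3$ is the group of the trefoil knot, so $\orb$ defines a
branched covering $\Sigma\to S^3$. Our hypothesis says that $\psi$ is
trivial on meridians, that is, $\psi$ is a character of $\pi_1(\Sigma)$.
The sphere has a Seifert fibration with Euler number $\pm1/6$, in which
the trefoil is a generic fiber and generic fibers represent $\theta$. It
lifts to $\Sigma$, with Euler number $\pm|\orb|/6k^2$. If the $\alpha_i$
are the multiplicities of the exceptional fibers of $\Sigma$, then (see
\cite{NR})
\begin{equation}\label{tors}
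|H_1(\Sigma,\ZZ)_{\rm tors}|=\frac{|\orb|}{6k^2}\prod_i\alpha_i.
\end{equation}

\begin{prop}\label{cubic}
In this situation, suppose that the product of $\orb$ is not central.
\begin{enumerate}
\item If $\psi=1$, then $|\orb|$ divides $6k^2$.
\item If $\psi$ has prime power order and is trivial on all fibers of
$\Sigma$, then $\psi=1$.
\end{enumerate}
\end{prop}
\begin{proof}
We work over either field. Let $\alpha,\beta$ be the operators
$-c\otimes\id$ and $-\id\otimes c$ on $M$. The symmetrizer is
$(1-\beta+\alpha\beta)(1-\alpha)$. So $u\in M$ lies in its kernel if and
only if $f(\sigma_1)=(1-\alpha)u$, $f(\sigma_2)=0$ defines a $1$-cocycle
of $\BB_3$. The classes obtained in this way are exactly those vanishing
on $\langle\sigma_1\rangle$, and by Shapiro's lemma they form
$H^1(\pi_1(\Sigma),\psi)$. The class of $f$ is zero if and only if
$u\in M^\alpha+M^\beta$. Hence the kernel has dimension $2s+h^1-h^0$,
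where $s$ is the number of $\sigma_1$-cycles in $\orb$ and
$h^i=\dim H^i(\pi_1(\Sigma),\psi)$. By \ref{rigid}(3), $h^1-h^0$ does not
change modulo any prime.

If $\psi=1$, this says that $H_1(\Sigma,\ZZ)$ is torsion-free, and (1)
follows from \eqref{tors}. Suppose that $\psi\ne1$ has $\ell$-power order
and is trivial on all fibers. Then $\psi$ comes from the base surface, of
genus $\gamma$ say. In characteristic $0$ every cocycle vanishes on the
generic fiber, which is central, and hence on all fibers. So
$h^1-h^0=2\gamma-2$. Modulo $\ell$ we have $h^0=1$ and $h^1\ge2\gamma$, a
contradiction.
\end{proof}

\begin{defn}
We say that $X$ is \emph{TI} if $\oT=C_{\oG}(\ox)$ has abelian preimage
in $G$ and meets its other conjugates trivially. In this case
$X\simeq\oX$, and the centralizer of any non-commuting pair in $X$ is
$Z$.
\end{defn}

The next lemma controls the cocycle.

\begin{lem}\label{norm}
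Let $X$ be TI. Let $\bar w\in\oG$ have prime order $\ell$ and normalize
$\oT$ without centralizing $\ox$. Suppose that
\begin{itemize}
\item the product of the $\ell$ conjugates $\bar w^i\ox\bar w^{-i}$ is $1$;
\item $\ell=2$, or $\ell^2\nmid|\oT|$;
\item $|C_{\oG}(\bar w):C_{\oT}(\bar w)|>2\ell$.
\end{itemize}
Then $q=-1$ and $x^{2\ell}\in G'$.
\end{lem}
\begin{proof}
Lift $\bar w$ to an $\ell$-element $w$. Let
$Y=\{w^ixw^{-i}\}$, and let $w^ixw^{-i}$ act on $V_x$ by $f(i)$. By
\ref{deg2}(2), $f(i)f(-i)=1$ for $i\not\equiv0\bmod\ell$. So the product
$z$ of the elements of $Y$ is the scalar $\pm q$, with sign $+$ if $\ell$
is odd. As $z\in x^\ell G'$, it is enough to prove that $N=2$.

Suppose that $N=\ell$ is odd. Since $\ell^2\nmid|\oT|$, the commutator of
$w$ with the $\ell$-part of $x$ is a scalar $\delta$. The $\ell$-part of
$f(1)f(-1)$ is then $(q\delta)(q\delta^{-1})=q^2\ne1$, which is false.

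Suppose now that $N\ne2,\ell$, and apply $S_w$ to $\oB$. The algebra
$\toba{V_Y}$ is a quantum linear space. Its component of multidegree
$(1,\dots,1)$ is a line, and gives an even line $u_Y$ of degree $z$. The
other multidegrees occurring in its coproduct are permuted freely by $w$,
so $u_Y$ is primitive. Conjugating $Y$ by $C_{\oG}(\bar w)$ we obtain at
least three such lines, in different Hurwitz orbits, all of degree $z$.
All entries of their braiding matrix equal $z^\ell=q^\ell$, which has
order $N\ge3$ in $\FF$. This contradicts \ref{known}(5).
\end{proof}

The following lemma is the main obstruction.

\begin{lem}\label{star}
Let $X$ be TI and $q=-1$, and suppose that
$Z\cap\langle x^2\rangle G'$ has prime power order. Let $\ell$ be a
prime, and let $C\le\oG$ be a cyclic group generated by the product
$\bar b$ of a non-commuting pair in $\oX$. Then at most $7$ elements
$\bar a\in C$ have the following properties:
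\begin{itemize}
\item $\ell$ divides $\ord\bar a$;
\item $\bar a$ is the product of a non-commuting pair in $\oX$ whose
Hurwitz orbit has size $m$, where $|C|/\gcd(|C|,m)$ is not a power of
$\ell$.
\end{itemize}
\end{lem}
\begin{proof}
We may assume that $\ell$ divides $|C|$. By \eqref{hol} and
\ref{deg2}(3), $\lambda=1$ for all non-commuting pairs. The preimage
$\widehat C$ of $C$ is abelian. Let $g\in\widehat C$ be an $\ell$-element
whose image has order $\ell$, and apply $S_g$ to $\oB$.

Let $\orb$ be the Hurwitz orbit of a non-commuting pair with product
$a\in\widehat C$, where $\ell\mid\ord\bar a$. Since
$\bar g\in\langle\bar a\rangle$, the orbit $\orb$ is stable under $g$,
and $\bar g$ permutes it freely because $X$ is TI. So the span of $\orb$
in $\oV\otimes\oV$ is a sum of Jordan blocks of size $\ell$. The
corresponding component of $\oB$ is its quotient by a line, and has
exactly one block of size $\ell-1$, the others being of size $\ell$. It
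therefore gives a line $W_\orb$ of degree $a$. This line is primitive,
because $S_g$ kills the span of $\orb$.

Let $W_a$ be the sum of the lines attached to the $\widehat C$-conjugates
of $\orb$. It is induced from the stabilizer of $\orb$ in $\widehat C$.
The image in $C$ of this stabilizer acts faithfully on $\orb$ and
commutes with the $m$-cycle $\sigma$, so its order divides $m$. If
$\bar a$ is as in the statement, it follows that $b$ has at least two
eigenvalues on $W_a$.

Fix a $\widehat C$-eigenvector $w_0\in W_b$. For a
$\widehat C$-eigenvector $w\in W_a$, the number $\tilde q$ of the pair
$w_0,w$ is the eigenvalue of $b$ on $w$ times that of $a$ on $w_0$. So we
can choose $w$ with $\tilde q\ne1$. Eight elements $\bar a$ would give a
space of diagonal type contradicting \ref{known}(5).
\end{proof}

\section{Nichols algebras over basic classes}\label{basic}

We write $\SL_n^+=\SL_n$ and $\SL_n^-=\operatorname{SU}_n$. For a group
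of Lie type we let $p$ be the characteristic, $F$ the Steinberg
endomorphism, and $Q$ the absolute value of the eigenvalues of $F$ on the
character lattice.

\begin{defn}
Let $V$ be elementary with $G=G'\langle x\rangle$, $G'$ quasisimple, and
socle $L$. We say that $V$ is \emph{basic} in the following cases.
\begin{itemize}
\item[(U)] $L=\PSL_2(Q)$, $Q$ is odd and $\ox$ is unipotent.
\item[(L)] $L=\PSL_2(Q)$, and $\ox$ lies in a non-split torus of
$\PGL_2(Q)$ and is not an involution.
\item[(A)] $L=\PSL_n^\epsilon(Q)$ with $n$ an odd prime, and
$\ox\in\PGL_n^\epsilon(Q)$ is irreducible with centralizer a torus.
\item[(T)] $L$ is of Lie type other than $A$, its simply connected form
has trivial center, and $\ox$ lies in a maximal torus of $L$ all of whose
non-trivial elements are regular.
\item[(S)] $L=\Al_n$ with $n$ prime, and $\ox$ is an $n$-cycle.
\end{itemize}
\end{defn}

We shall only consider groups $L$ with no exceptional Schur multiplier.
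In each case $x$ induces on $G'$ either an inner automorphism or one
coming from a torus. So it commutes with every element of $G'$ that
induces the same automorphism as a power of $x$, and $C_G(G')=Z$.
Moreover $X$ is TI. In cases (L) and (A) this holds because a non-scalar
element of a field of prime degree generates it. In case (T) it holds
because centralizers of semisimple elements are connected. In particular
$\dim V_x=1$, and section \ref{reduction} applies.

\subsection{Two cases settled in degree $3$}

\begin{prop}\label{unip}
Case {\rm(U)} does not occur for large $Q$. If it occurs for $Q=5$, then
$N=5$.
\end{prop}
\begin{proof}
The group $G'$ is a quotient of $\SL_2(Q)$. Let $x(u)$ be the upper
unitriangular matrix with entry $u$. Up to an automorphism,
$x=\nu x(1)$ with $\nu\in Z$. Let $x(u)$ act on $V_x$ by $\chi(u)$. By
\ref{deg2}(2), $\nu^2\chi(u+u^{-1})=1$ for all squares $u\ne0,1$. If
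$\chi\ne1$ then $|\sum_{v\ne0}\chi(v^2+v^{-2})|\le4\sqrt Q$ by Weil's
bound, which is impossible for large $Q$. If $\chi\ne1$ and $Q=5$, then
$q^2=\chi(4)$, so $N=5$. We may thus assume that $\chi=1$ and $q=\nu=-1$.

For $v\in\FF_p^2$ let $T_v(w)=w+\det(v,w)v$. Put $v_1=(1,0)$, $v_2=(0,1)$
and $v_3=(-1,1)$. The pair $T_{v_1},T_{v_2}$ has $m=3$, and the cube of
its product is the matrix $-1$. By \eqref{hol} and \ref{deg2}(3), this
matrix acts trivially on $V$. So $V$ has the constant cocycle $-1$, and
$\psi=1$ for all orbits of triples.

If $p=3$, this pair generates a proper subrack with $4$ elements. Its
Nichols rank is $72$, and drops to $36$ modulo $2$ \cite{GHV}. This
contradicts \ref{rigid}(1).

Let $p\ge5$. Consider triples of transvections and their invariants
$(A,B,C)=(\det(v_1,v_2),\det(v_2,v_3),\det(v_1,v_3))$. These are defined
up to changing two signs and, when non-zero, determine the triple up to
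conjugation by $\SL_2(p)$. The generators of $\BB_3$ send $(A,B,C)$ to
$(-A,C,B+AC)$ and to $(C+AB,-B,A)$. Our triple has invariants $(1,1,1)$,
and its orbit $\orb$ meets exactly four classes:
$$(1,1,1),\quad(-1,1,2),\quad(1,2,-1),\quad(2,1,-1).$$
The product is $-\left(\begin{smallmatrix}1&0\\3&1\end{smallmatrix}
\right)$, which generates its own centralizer in $\PSL_2(p)$. So $k=p$
and $|\orb|=4p$. This does not divide $6p^2$, contrary to \ref{cubic}(1).
\end{proof}

We record a description of the pairs in case (L). Let $y_1\in\GL_2(Q)$ be
irreducible, with trace $\tau$ and determinant $\delta$. Write
$M_2(\FF_Q)=K\oplus Kj$, where $K=\FF_Q[y_1]$, and look for $y_2=u+vj$
with the same trace and determinant and with $\tr(y_1y_2)=\delta t$. The
two traces determine $u$, and then $v$ is found from a norm equation. So
$y_2$ exists for every $t$, and it commutes with $y_1$ if and only if
$t\in\{2,\ \tau^2/\delta-2\}$. If it does not, then $s=y_1y_2-\delta$ is
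invertible, commutes with $y_1y_2$, and satisfies $sy_2=y_1s$. Therefore
$\sigma$ acts on the pair as conjugation by $s$. If
$t=-\eta-\eta^{-1}$ with $\eta\neq\pm1$, the eigenvalues of $s$ have
ratio $\eta$, and $\bar y_1\bar y_2=\bar s^2$. We conclude:
\begin{equation}\label{pairs}
\parbox{.82\textwidth}{Outside one conjugacy class, for every semisimple
$\bar s\in\PGL_2(Q)$ of order $>2$ there is a non-commuting pair in $\oX$
with product $\bar s^2$ and with $m=\ord\bar s$.}
\end{equation}

\begin{prop}\label{eight}
Case {\rm(L)} does not occur with $Q=8$ and $\ord\ox=3$.
\end{prop}
\begin{proof}
Here $G=L\times Z$, and $\oX$ is the set of all elements of order $3$.
Apply \ref{norm} to an involution inverting $\ox$. We get $q=-1$, and
$x=\nu\ox$ with $\nu^4=1$ and $\nu^3=-1$. So $Z=\{\pm1\}$. As $|\oT|=9$,
every $\psi$ takes values in the cube roots of unity. By the above
description, the products of non-commuting pairs are exactly the elements
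of orders $7$ and $9$, and for these pairs $m$ is $7$ or $9$. In
particular no involution lies in $\oX\,\oX$. By \eqref{hol} and
\ref{deg2}, $\lambda=1$ for all pairs.

Let $\iota$ be an involution, and let $y\in\oX$ not be inverted by
$\iota$. Then $\iota y^{-1}$ has order $7$ or $9$. So there is an orbit
$\orb$ of triples with product $\iota$, and $k=2$. The first two entries
of a triple in $\orb$ never commute, for otherwise
$\iota\in\oX\cup\oX\,\oX$. So the $\sigma_1$-cycles have length $7$ or
$9$, and $\theta$ permutes them freely. Hence $|\orb|=14i+18j$, which
cannot divide $24$. By \ref{cubic}(1), $\psi\ne1$.

On the other hand, $\psi$ is trivial on the generic fiber $\theta^2$. A
fiber of multiplicity divisible by $3$ would give a triple fixed by
$(\sigma_1\sigma_2)^2$. Such a triple has the form $(y,\iota y\iota,y)$
with $(y\iota)^3=1$, which puts $\iota$ in $\oX\,\oX$. So there is no
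such fiber, and $\psi$ is trivial on all fibers. This contradicts
\ref{cubic}(2).
\end{proof}

\subsection{The remaining cases}
The next lemma is due to Gow \cite{Gow} when $\oG=L$. His argument works
for cosets, and we recall it.

\begin{lem}\label{gow}
In cases {\rm(A)} and {\rm(T)}, every semisimple $b\ne1$ in $\ox^2L$ lies
in $\oX\,\oX$.
\end{lem}
\begin{proof}
The number of factorizations is a positive multiple of
$\sum_\chi\chi(\ox)^2\omega_\chi(b^{-1})$, where $\omega_\chi$ is the
central character of $\chi\in\operatorname{Irr}\oG$. A $p$-block of $\oG$
either has full defect or consists of one character $\mu\St$, where $\mu$
is a character of $\oG/L$. In the first case $\omega_\chi(b^{-1})$
vanishes modulo a prime above $p$, since $b$ centralizes no Sylow
$p$-subgroup. Each $\mu\St$ contributes
$|b^{\oG}|\St(b)/\St(1)$, which is prime to $p$. Since $|\oG:L|$ is also
prime to $p$, the sum is not zero.
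\end{proof}

\begin{prop}\label{tori}
Only finitely many groups $L$ occur in cases {\rm(L)}, {\rm(A)} and
{\rm(S)}, and only finitely many of each rank occur in case {\rm(T)}.
\end{prop}
\begin{proof}
Let $L$ be large. We first apply \ref{norm}. In case (L) let $\bar w$ be
an involution inverting $\oT$, and in case (A) let it induce the
Frobenius automorphism of order $n$. In cases (T) and (S), the normalizer
of $\oT$ is a Frobenius group with kernel $\oT$. It is larger than $\oT$,
since $L$ is not a Frobenius group, and we take $\bar w$ of prime order
in a complement. The first two conditions of \ref{norm} are then clear.
The third holds because centralizers in $L$ are large (see \cite{FG} for
groups of Lie type). So $q=-1$, and $\langle x^2\rangle G'/G'$ has order
dividing $\ord\bar w$.

It follows that $Z\cap\langle x^2\rangle G'$ is a $2$-group in case (L),
an $n$-group in case (A), and of order $1$ or $\ord\bar w$ in case (T).
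In case (S), write $x=\nu x_0$ with $x_0\in G'$ of order $n$. The order
of $\nu$ divides both $2n$ and $4\ord\bar w$, so $Z$ is a $2$-group. Thus
\ref{star} applies in all cases, and we shall contradict it.

\emph{Case} (L). Powers of $2$ and $3$ are consecutive only finitely
often. Hence one of the two cyclic maximal tori $C$ of $L$ does not have
prime power order. Let $d$ be the least prime divisor of $|C|$ and let
$\ell$ be another one. The group $C$ consists of the squares in a torus
of $\PGL_2(Q)$, so it has a generator $\bar b$ given by \eqref{pairs}.
Now let $\bar s$ run over the generators of the subgroup of index $d$ in
$C$. Then \eqref{pairs} gives many elements $\bar a=\bar s^2$ with
$m=|C|/d$, and their order is divisible by the odd prime $\ell$.

In the other cases we choose $C$, a divisor $d$ of $|C|$ which is $4$ or
an odd prime, and a prime divisor $\ell$ of $|C|$ with $\ell\nmid d$. We
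take for $\bar a$ the generators of the subgroup of index $d$. As
$m\in\{\ord\bar a,\,2\ord\bar a\}$, the number $|C|/\gcd(|C|,m)$ is a
divisor of $d$ greater than $1$. It remains to check that a generator of
$C$, and many elements $\bar a$, are products of non-commuting pairs.

\emph{Case} (A). Let $C$ be the intersection of $\oG$ with a cyclic torus
of order $Q^{n-1}-1$ in $\PGL_n^\epsilon(Q)$. Then $CL=\oG$, and $C$ has
index $1$ or $n$ in the torus. For odd $Q$ take $d=4$. For even $Q$ take
a prime $d$ dividing one of the coprime numbers $Q^{(n-1)/2}\pm1$, chosen
not divisible by $n$. In both cases $\ell$ exists, and the subgroup of
index $d$ has many generators in the coset $\ox^2L$. The group $C$ also
has a generator in this coset. All these elements lie in $\oX\,\oX$ by
\ref{gow}. The pairs do not commute, since $\gcd(|C|,|\oT|)$ divides $n$.

\emph{Case} (T). If $L$ is not a Suzuki or Ree group, it has a semisimple
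cyclic subgroup $C$ of order $Q^2-1$, inside a subgroup of type $A_2$ or
$B_2$. Take $d=4$ for odd $Q$ and $d=3$ for even $Q$. For the Suzuki and
Ree groups put $Q_0=Q^2$. In characteristic $2$ there is a cyclic
subgroup $C$ of order $Q_0\pm\sqrt{2Q_0}+1$ divisible by $d=5$. In
characteristic $3$ there is one of order $(Q_0+1)/2$ or
$Q_0\pm\sqrt{3Q_0}+1$ divisible by $d=7$. The $d$-part of $|C|$ is
$O(\log Q_0)$, so $\ell$ exists. We apply \ref{gow} again. The rank being
fixed, $\oX\cap\oT$ has bounded size, so only boundedly many elements of
$C$ are products of commuting pairs.

\emph{Case} (S). Let $C$ be generated by an element of cycle type
$(3,5,n-8)$, and let $d=3$, $\ell=5$. Each element $y$ under
consideration has at most $9$ cycles and is not an $n$-element. The
irreducible characters of $\Al_n$ which do not vanish at $\ox$ are the
exterior powers $\Lambda^j$ of the standard character for $j<(n-1)/2$,
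with value $\pm1$, and the two halves of $\Lambda^{(n-1)/2}$, with
$|\chi(\ox)|^2\le n$. Since $|\Lambda^j(y)|\le2^9$, we get
$\sum_\chi\chi(\ox)^2\chi(y^{-1})/\chi(1)=1+O(1/n)$. So $y\in\oX\,\oX$,
and the pair does not commute.
\end{proof}

\section{Reduction to basic classes}\label{descent}

\begin{thm}\label{socles}
Only finitely many simple groups are socles of elementary modules.
\end{thm}

We argue by contradiction, with a sequence of elementary modules whose
socles $L$ have unbounded order. The words ``large'' and ``bounded''
refer to this sequence, and we take subsequences without mention. By
\ref{pass} we assume that $G=G'\langle x\rangle$ with $G'$ quasisimple.
By section \ref{basic} it suffices to pass to a basic module with large
socle (of bounded rank in case (T)), or to the module of \ref{eight}.
Sporadic groups play no role. For standard facts on groups of Lie type we
refer to \cite{GLS}.

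\subsection{Alternating groups}
Let $L=\Al_n$. By \cite[Thms.~3.6 and 4.1]{AFGV}, for large $n$ the
element $\ox$ is a transposition, a $3$-cycle, or a cycle of prime length
$n$ or $n-1$. The last possibility leads to case (S). The $3$-cycles of
$\Al_4$ form two non-commuting orbits of size $4$, which \ref{known}(2)
forbids. Transpositions are excluded by \ref{known}(4) and the following
remark.

\begin{rem}\label{cover}
Let $\oX$ be the class of transpositions of $\Sy_n$, with $n=5$ or
$n\ge8$. Then $X\to\oX$ is bijective. For otherwise the lifts of disjoint
transpositions do not commute. The elements of $X$ lying over
$\Sy_3\times\Sy_2$ then include an orbit of size $\ge6$ which does not
commute with another orbit, contrary to \ref{known}(2).
\end{rem}

\subsection{Groups of Lie type}
Let $\bG$ be the simply connected algebraic group of $L$, of rank $r$.
The automorphism $\ox$ is induced by a bijective endomorphism of $\bG$
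commuting with $F$. Let $e$ be the order of $\ox$ modulo inner-diagonal
automorphisms, so that $e=O(\log Q)$.

\begin{lem}\label{torus}
Let $Q$ be large. Let $\bT$ be a maximal torus, or the maximal toral
quotient of a Borel subgroup, which is stable under $F$ and $\ox$.
Suppose that $e=1$ or that $\ox^e$ acts trivially on $\bT$. Then $\ox$ is
inner-diagonal and acts trivially on $\bT$.
\end{lem}
\begin{proof}
Suppose that no $\ox F^j$ is an automorphism of algebraic groups. Then
$\langle\ox,F\rangle$ contains a Steinberg endomorphism with parameter at
most $\sqrt Q$. So $\ox$ has at most $(\sqrt Q+1)^r$ fixed points on
$\bT^F$, a group with $r$ generators and order at least $(Q-1)^r$. Hence
$|[\bT^F,\ox,\ox]|\ge((\sqrt Q-1)/e)^r$. The center of $\bG$ has order at
most $r+1$, so the image in $L$ violates \eqref{seven}.

We may therefore take $\ox$ algebraic. If it acts non-trivially on $\bT$,
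let $\bT_1=[\bT,\ox]$, of dimension $r_1\ge1$. On $\bT_1$ the kernel of
$1-\ox$ has order at most $2^{r_1}$, so
$|[\bT_1^F,\ox,\ox]|\ge((Q-1)/4)^{r_1}$. Also $\bT_1$ contains at most
$4^{r_1}$ central elements. This is clear outside type $A$. In type $A$,
either $\ox$ is inner and fixes the center, or $r\le2r_1+1$. Again
\eqref{seven} is violated. So $\ox$ acts trivially on $\bT$, and is then
inner-diagonal.
\end{proof}

\emph{Step 1: $\ox$ normalizes a proper parabolic subgroup.} For every
such subgroup $P$, the group $P\langle\ox\rangle$ has no components. By
\ref{local}, $\ox$ lies in its solvable radical. Hence $\ox$ fixes all
chambers in the building of each non-solvable simple factor of the Levi
quotient of $P$.

Take $P$ minimal, of type $J$ in the relative Dynkin diagram $\Pi$.
Suppose first that $Q\ge4$. Then all Levi factors are non-solvable, so
$J=\emptyset$. If $\ox$ has more than one orbit on $\Pi$, then each node
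lies in a proper stable subset, and $\ox$ fixes all chambers adjacent to
a fixed chamber. The building being connected, $\ox=1$, which is absurd.

If $Q<4$ then $\Pi$ is large. Factors of relative rank $\ge2$ are
non-solvable, so $J$ contains no two adjacent nodes. Given any node, add
to $J$ the orbits of this node and of one of its neighbors. The result is
a proper stable subset in which the node belongs to a non-solvable
factor. As before, $J=\emptyset$ and $\ox=1$.

So $Q$ is large, $\ox$ normalizes a Borel subgroup $B$, and it is
transitive on $\Pi$. By \ref{torus}, $\ox$ is inner-diagonal, so
$|\Pi|=1$. Let $U=O_p(B)$. A non-trivial semisimple part of $\ox$ would
act on $U/U'$ as a scalar $\ne1$, against \eqref{seven}. So $\ox\in U$.
Moreover $\ox$ is not an involution with $p=2$, since such an involution
inverts a torus, against \ref{torus}.

If $L=\PSL_2(Q)$ we are now in case (U). Otherwise $L$ is a unitary,
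Suzuki or Ree group of relative rank one. If $\ox\notin U'$ then $\ox^B$
generates $U$ and $\ox^U$ is large, against \ref{local}(1). So
$\ox\in U'$, whence $p$ is odd. In the unitary group $\ox$ lies in a
subgroup $\SL_2(Q)$, and we pass to case (U). In ${}^2G_2(Q^2)$ the
element $\ox$ has order $3$. It is conjugate either into $\PSL_2(Q^2)$ or
into ${}^2G_2(3)'=\SL_2(8)$ \cite{W}, and we pass to case (U) or to
\ref{eight}.

\medskip
From now on $\ox$ normalizes no proper parabolic subgroup. By the
Borel--Tits theorem it normalizes no non-trivial $p$-subgroup of $L$, and
this property is inherited when we pass to a subgroup in the same
characteristic. In particular $\ox$ centralizes no such subgroup of Lie
type. Recall from \ref{pass} that $\ox$ cannot permute non-trivially the
components of a subgroup.

\medskip
\emph{Step 2: $Q$ is large.} Let $t\ne1$ be an inner-diagonal
automorphism commuting with $\ox$. It is semisimple. If it is not
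regular, its centralizer in $L$ has a component of smaller dimension,
with parameter at least $Q$, and we pass to that component. So we may
assume that all such $t$ are regular.

Take $t=\ox^e$ if this is not $1$. Otherwise take any $t\ne1$ in
$C_L(\ox)$; it exists because a non-abelian simple group has no
fixed-point-free automorphism. Applying \ref{torus} to the connected
centralizer of $t$, we see that $\ox$ lies in a maximal torus $T$ of the
inner-diagonal group. All non-trivial elements of $T$ are regular.

Suppose that $\bG=\SL_n$. Then $T$ is irreducible and $n$ is prime, since
otherwise a scalar on a block, or an element of a subfield, is not
regular. If the centralizer of $\ox$ were larger than $T$, there would be
a matrix $h$ whose commutator with a lift of $\ox$ is a scalar of order
$n$. Then $\ox$ would normalize the maximal torus centralizing $h$ and
act on it as an $n$-cycle, contrary to \ref{torus}. So we are in case (L)
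or (A).

In the other types, $|Z(\bG)^F|$ divides $|T|$. Its prime divisors are
smaller than the Coxeter number, while the order of a regular element is
not. So $Z(\bG)^F=1$ and we are in case (T). We are done if the rank is
bounded. If it is not, $L$ is classical, and by regularity $\ox$ is
irreducible on a non-degenerate subspace of large dimension of the
natural module. This is treated in Step 4.

\medskip
\emph{Step 3: $Q$ is bounded.} Then $L$ is classical of large rank, and
$e$ is bounded. We first note that an automorphism of bounded order of
such a group normalizes a non-trivial $p$-subgroup. Indeed, let $y$ be a
power of it of prime order. The centralizer of $y$ has either a
non-trivial normal $p$-subgroup or a classical component of large rank,
and we use induction on the order.

Let $s$ be a linear lift of the semisimple element $\ox^e$. By what we
have just seen, the irreducible constituents of $s$ on the natural module
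have bounded multiplicities. So one of them has large dimension. Let $E$
be its isotypic component, and let $K$ be the field generated by $s$ on
$E$. The elements of $K^\times$ which preserve the form (extended dually
if $E$ is totally isotropic, and trivially elsewhere) form a large cyclic
group $A$ generating $K$.

Apply \eqref{seven} to the product of the boundedly many conjugates of
$A$ under $\ox$. It shows that $\ox$ centralizes a subgroup of bounded
index in $A$, modulo scalars. So $\ox$ normalizes $A$, and acts on it by
a map $z\mapsto z^{\pm p^i}$, which must be the identity. Hence $\ox$ is
induced by a linear map which stabilizes $E$ and commutes with $K$. As it
normalizes no parabolic subgroup, $E$ is non-degenerate (it is the whole
module in the linear case).

If $\dim_KE\ge2$, we pass to a linear or unitary group over the large
field $K$ and return to Step 2. Otherwise $\ox$ is irreducible on $E$.

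\medskip
\emph{Step 4: $\ox$ is irreducible on a non-degenerate subspace of large
dimension.} We pass to the classical group of this subspace. Then $\ox$
is multiplication by an element of a field, and it normalizes the
following subgroups:
\begin{itemize}
\item $\SL_2(Q^n)$ in $\operatorname{Sp}_{2n}(Q)$;
\item $\Omega_4^-(Q^{n/2})\simeq\PSL_2(Q^n)$ in $\Omega^-_{2n}(Q)$, for
even $n$;
\item $\operatorname{SU}_n(Q)$ in $\Omega^-_{2n}(Q)$, for odd $n$;
\item $\SL_\ell^\epsilon(Q^{n/\ell})$ in $\SL^\epsilon_n(Q)$, for each
prime $\ell\mid n$.
\end{itemize}
So we reach a large group $\PSL_n^\epsilon(Q)$ with $n$ prime. If its
field is large, Step 2 gives case (L) or (A). If the field is bounded,
then $\ox$ is irreducible and $n\nmid Q-\epsilon$, so we are in case (A).
This proves \ref{socles}.\qed

\section{Classification of Nichols algebras of dimension $<2^{23}$}

Let $S$ be a set of linearly independent homogeneous vectors of $V$, and
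let $\mathfrak B_S$ be the subalgebra they generate. It is a left coideal
subalgebra. If $V$ has finite Nichols rank, then $\mathfrak B_S$ is a
Frobenius algebra, and $\mathfrak B_{S'}$ is free over it for
$S\subseteq S'$ (see \cite{Sk}, \cite[\S6.3]{HS}). It follows that
\begin{equation}\label{free}
\dim\toba V\ge2^{\dim V-|S|}\dim\mathfrak B_S.
\end{equation}
For simple $V$ we also have $\dim\toba V\ge N^{\dim V}$ \cite{G}.

Suppose that $q=-1$ and $S=\{v,v'\}$, with $v\in V_y$ and $v'\in V_{y'}$.
Then $\mathfrak B_S$ is spanned by alternating words (compare
\cite{BLM}). If the two words of some length are linearly dependent, all
longer words vanish. By the Frobenius property, the two words of maximal
length $n$ are non-zero and proportional. Hence
\begin{equation}\label{two}
\dim\mathfrak B_S=2n,\qquad
yy'y\cdots=y'yy'\cdots\quad(n\text{ factors on each side}).
\end{equation}

\begin{thm}\label{small}
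The elementary modules of Nichols rank $<2^{23}$ are the following known
ones.
$$\begin{array}{|l|c|c|l|}\hline
\text{Support}&\dim V&N&\text{Nichols rank}\\ \hline
\text{transpositions of }\Sy_3&3&2&12\\ \hline
\text{tetrahedron}&4&2,\ 3&72,\ 5184\\ \hline
\Aff(5,2),\ \Aff(5,3)&5&2&1280\\ \hline
\text{transpositions (two cocycles) or $4$-cycles of }\Sy_4&6&2&576\\
\hline
\Aff(7,3),\ \Aff(7,5)&7&2&326592\\ \hline
\text{transpositions of }\Sy_5\text{ (two cocycles)}&10&2&8294400\\
\hline
\end{array}$$
\end{thm}
\begin{proof}
If $G$ is solvable this is \ref{known}(3). Otherwise $|X|\le22$, and
$\oG$ is an almost simple group generated by a conjugacy class with at
most $22$ elements. In particular it is a transitive group of degree
$\le22$. The possibilities are \cite{At}: the three non-trivial types of
classes of $\Al_5$; the elements of type $(2,3)$ in $\Sy_5$; the
involutions of $\PSL_2(7)$; and, up to automorphisms, the transpositions
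of $\Sy_5$, $\Sy_6$ and $\Sy_7$. In each case $X\simeq\oX$, by size or by
\ref{cover}.

The involutions of $\Al_5$ contain $\Aff(5,-1)$, against \ref{known}(3).
The $3$-cycles of $\Al_5$ violate \ref{known}(2) inside $\Al_4$, and the
involutions of $\PSL_2(7)$ violate it inside $\Sy_4$. The transpositions
of $\Sy_6$ and $\Sy_7$ are excluded by \ref{known}(4). The $5$-cycles of
$\Al_5=\PSL_2(5)$ fall in case (U). By \ref{unip} they need $N=5$, and
then the Nichols rank is at least $5^{12}>2^{23}$.

Let $X$ be the class $(2,3)$, of size $20$. Since $3^{20}>2^{23}$, we
have $q=-1$. Take
$$y_1=(12)(345),\qquad y_2=(13)(245),\qquad y_3=(34)(125).$$
Any two of these have trivial common centralizer, and $y_1y_2$, $y_1y_3$,
$y_2y_3$ have orders $5$, $3$, $2$. By \eqref{two}, the three pairs give
subalgebras whose dimensions are divisible by $10$, $6$ and $8$. So the
triple gives a subalgebra of dimension divisible by $120$. By
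\eqref{free}, the Nichols rank is at least $120\cdot2^{17}>2^{23}$.

Finally, let $X$ be the transpositions of $\Sy_5$. Applying
\ref{known}(3) to $\Sy_4$, we get $\dim V_x=1$ and $q=-1$. The
centralizer of $x$ is generated by $x$ and the three elements $y\in X$
commuting with it. These are conjugate in the centralizer, and
$y^2=x^2$. So they act on $V_x$ by a common sign. This gives the two
known modules, both of Nichols rank $8294400$ (see \cite{Ve},
\cite[\S1.1]{FK}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal E$ be the set of isomorphism classes of elementary braided
vector spaces of Nichols rank $\ge2^{23}$. Their groups are not solvable
by \ref{known}(3). So $\mathcal E$ is finite by \ref{almost},
\ref{finite} and \ref{socles}.

Given $V$, replace the group by the one generated by the support, acting
faithfully, and decompose $V$ into simple modules. If these can be
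divided into two non-empty families with $c^2=\id$ between them, we use
induction on $\dim V$. Otherwise, either the group is abelian and $V$ is
of diagonal type, or $V$ is a braid-indecomposable sum of at least two
simple modules over a non-abelian group, or $V$ is elementary. In the
last case we apply \ref{small}.
\end{proof}

\begin{cor}\label{cors}
\begin{enumerate}
\item For all but finitely many non-abelian finite simple groups $L$, a
finite dimensional pointed Hopf algebra with group of group-likes $L$ is
the group algebra of $L$.
\item There is an integer $M$ such that every Nichols algebra over a
finite group whose dimension is finite and prime to $M$ is of diagonal
type. In particular, for all but finitely many primes $p$ this holds in
dimension $p^n$, for every $n$.
\end{enumerate}
\end{cor}
\begin{proof}
Any other such Hopf algebra gives a simple Yetter--Drinfeld module over
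$L$ of finite Nichols rank. Its support is not $\{1\}$, because the
trivial braiding gives a symmetric algebra. So the module is elementary
with socle $L$, and (1) follows from \ref{socles}.

The non-diagonal modules listed in \cite{HV1,HV2} and in \ref{small} all
have even Nichols rank. For (2) we can therefore take for $M$ twice the
product of the Nichols ranks of the members of $\mathcal E$.
\end{proof}

\end{document}
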